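# Degree bounds for invariants of reductive groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p>0$, and let $V$ be a $G$-module of dimension $n$. We give an explicit bound, independent of $p$, for the degrees of generators of $k[V]^G$. It is doubly exponential in $n$, and we show that this is the true order of growth. For every $p$ and every $G$ that is not a torus, including $SL_2$, there are modules with uniformly bounded weights that need generators of degree at least $2^{2^{cn}}$. So Derksen's polynomial bound fails in every positive characteristic. Polynomial bounds do hold for the null cone and for separating invariants. They also hold for generators once $p$ exceeds a polynomial in the weights.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$, and all modules are rational. For a finite-dimensional $G$-module $V$, we consider three numbers.

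- $\beta(G,V)$ is the least $d$ such that $k[V]^G$ is generated in degrees $\le d$, or $\infty$ if there is none.
- $\beta_{\rm sep}(G,V)$ is the least $d$ such that the invariants of degree $\le d$ separate the same points as all invariants do.
- $\sigma(G,V)$ is the least $d$ such that the homogeneous invariants of degrees $1,\dots,d$ define the null cone.

### 1.1. The problem and previous results

Bounding $\beta(G,V)$ for reductive $G$ is a basic problem of constructive invariant theory; see [DM3, §2.1]. In characteristic zero, Popov [Po] gave the first general explicit bound. Derksen [De] then proved
$$\beta(G,V)\le\max\{2,\ \tfrac38\dim(V)\,\sigma(G,V)^2\}.\tag{1}$$
For fixed $G$, he also bounded $\sigma(G,V)$ by a polynomial in the degree of the matrix coefficients of $V$.

In characteristic $p$, the ring $k[V]^G$ is finitely generated by the theorems of Nagata and Haboush [Hab], and Kemper [Ke] gave an algorithm to compute it. The following bounds were known.

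- For finite $G$, Symonds [Sy] proved $\beta(G,V)\le\dim(V)(|G|-1)$ when $\dim V,|G|\ge2$.
- Derksen and Makam obtained upper bounds using good filtrations, notably for quivers [DM1] and for good modules in large characteristic [DM2].
- They proved exponential lower bounds for certain cubic forms and tensors [DM3]. There the group grows with the module, so these examples are compatible with Derksen's bound.
- For a fixed group and copies of a fixed module, lower bounds linear in $\dim V$ are known [Ri, DKZ, KLO].

To my knowledge, no explicit bound covering all modules of a connected reductive group was known in characteristic $p$. Nor was it known whether Derksen's bound remains true there. We settle both questions.

### 1.2. Results

Let $G$ be connected reductive, with maximal torus $T$, rank $\ell\ge1$, $N$ positive roots, and dimension $m=\ell+2N$. Let $\rho$ be half the sum of the positive roots. Fix a finite set $\Gamma$ of cocharacters of $T$ that contains all coroots and spans the cocharacter space over $\mathbb Q$. Put
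$$\|\lambda\|=\max_{\gamma\in\Gamma}|\langle\lambda,\gamma\rangle|.$$
A module has *height* $\le a$ if all its weights have norm $\le a$. Let $\kappa$ be the largest norm of a Weyl conjugate of $2\rho$.

For integers $n,a\ge1$, let $\beta_G(n,a)$ be the supremum of $\beta(G,V)$ over all $V$ of dimension $\le n$ and height $\le a$. Put
$$\Delta=(2ma)^{2m^2}.$$

**Theorem A.**

1. For every $p$, we have $\beta_G(n,a)\le 2^{\,4\Delta^3\cdot16^n}$.
2. If $p\ge a(a+1)^N+m$, then $\beta_G(n,a)\le n\Delta$.
3. Suppose that $G$ is not a torus and $a\ge\kappa^7p^{13}$. Then $\beta_G(n,a)>2^{2^r}$ for all integers $r\ge1$ and $n\ge Cp^{4N}r$. Here $C$ is an absolute constant.

In particular, for fixed $G$, $p$ and $a$ as in part 3,
$$\log\log\beta_G(n,a)=\Theta(n).$$
In characteristic zero, $\beta_G(n,a)$ itself is $O(n)$ by Derksen's theorem.

**Theorem B.** For every $p$ and every $V$ of height $\le a$,
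$$\sigma(G,V)\le\Delta\qquad\text{and}\qquad\beta_{\rm sep}(G,V)\le(2ma)^{4m^3}.$$

Theorems A and B show that inequality (1) fails by a doubly exponential margin. The lower bound does not need reductivity.

**Theorem C.** Let $G$ be any linear algebraic group whose identity component is not a torus. There are a constant $c>0$, a finite-dimensional subspace $\mathcal C\subset k[G]$ and an infinitesimal subgroup scheme $H_0\subset G$ with the following property. For every large $n$, there is an $n$-dimensional $G$-module $V$, with matrix coefficients in $\mathcal C$, such that
$$\beta(H,V)\ge2^{2^{cn}}$$
for every closed subgroup scheme $H$ with $H_0\subset H\subset G$. For $G=\mathbb G_a$, one can take $H_0=\alpha_{p^7}$.

Bunnett [Bu] recently proved that $k[V]^{\mathbb G_a}$ is finitely generated in characteristic $p$. Theorem C shows that its generators can have doubly exponential degree. It also shows that Symonds's bound does not extend to finite group schemes.

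### 1.3. Method

The proof of Theorem B resembles an argument that Xia [Xia] used for the Chevalley restriction theorem for commuting schemes. A characteristic-free degree bound from commutative algebra confines the problem to modules of bounded height. For large $p$ such modules have good filtrations, so invariants lift. In Section 2 we state Xia's Koszul argument in general form, for Theorem A(2) and Corollary 3.3, and we use a Steinberg module to make the lifting step work for every $p$. The upper bounds follow in Sections 3 and 4.

Doubly exponential estimates enter Xia's argument through Castelnuovo–Mumford regularity, and ours through elimination. Sections 5 and 6 show that for our problem they cannot be avoided. The main new construction is Theorem 5.1. It realizes the syzygy module of any matrix of linear forms as a quotient of a module of covariants of a fixed group.

## 2. Lifting invariants in bounded height

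In Sections 2–4, $G$ is connected reductive. Call a module *good* if it has a filtration by induced modules $\nabla(\lambda)$. We use two standard facts [Ja, II.4 and II.5.6], [Ma].

**(G1)** A good module $M$ has $H^1(G,M)=0$. Extensions and tensor products of good modules are good. So is the quotient of a good module by a good submodule.

**(G2)** If $M$ has height $\le b$ and $p\ge b+m$, then $M$ is semisimple and good.

For (G2), note that $\langle\rho,\alpha^\vee\rangle\le N<m$ for every root $\alpha$. Thus every dominant weight of $M$ lies in the bottom alcove, where the simple, induced and Weyl modules coincide.

The next lemma is the argument of [Xia, Section 3] in general form. The case $I=S$ goes back to [AJ].

**Lemma 2.1.** Let $L$ have dimension $n$ and height $\le a$. Let $I$ be a nonzero $G$-stable homogeneous ideal of $S=\operatorname{Sym}L$. If $p\ge a(n+\operatorname{reg}I)+m$, then $I$ is good. In particular, $S$ is good if $p\ge an+m$.

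*Proof.* We prove that $I_d$ is good by induction on $d$. The degree $d$ part of the Koszul complex of $I$ has terms $K_i=I_{d-i}\otimes\bigwedge^iL$ and homology $H_i=\operatorname{Tor}^S_i(I,k)_d$.

For $i\ge1$, the module $K_i$ is good by induction, (G2) and (G1). The module $H_i$ has height $\le ad$, and it vanishes unless $d\le n+\operatorname{reg}I$. So every $H_i$ is good by (G2).

Let $B_i\subset Z_i\subset K_i$ be the boundaries and cycles. We have $B_n=0$. If $B_i$ is good, then so is $Z_i$, and for $i\ge1$ so is $B_{i-1}\cong K_i/Z_i$. Descending on $i$, we find that $Z_0=I_d$ is good. ∎

The next lemma is a quantitative form of Haboush's argument [Hab]. Its bound does not involve $p$.

**Lemma 2.2.** Let $M$ be a finite-dimensional module of height $\le b$, where $b\ge1$. Let $\lambda:M\to k$ be a nonzero invariant linear form, extended to an algebra map $\operatorname{Sym}M\to k$. Then there is $F\in(\operatorname{Sym}^eM)^G$ with $\lambda(F)=1$ and $1\le e\le(b+m)^{2N}$.

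*Proof.* If $p\ge b+m$, then $M$ is semisimple and we can take $e=1$.

Otherwise, let $q$ be the least power of $p$ greater than $b$. Then $q\le pb\le(b+m)^2$. After passing to a finite central cover of $G$, we may assume that $\rho$ is a character. The Steinberg module $\mathrm{St}=\nabla((q-1)\rho)$ is self-dual and has dimension $q^N$ [Ja, II.3.18].

Put $M'=\ker\lambda$. For every weight $\mu$ of $M'$, the weight $\mu+(q-1)\rho$ is dominant. By the tensor identity and Kempf's vanishing theorem, $M'\otimes\mathrm{St}$ is good. Hence $H^1(G,M'\otimes\operatorname{End}\mathrm{St})=0$.

So the identity of $\mathrm{St}$ lifts along $\lambda\otimes1$ to an invariant element of $M\otimes\operatorname{End}\mathrm{St}$. View this element as a $q^N\times q^N$ matrix with entries in $M$, and let $F$ be its determinant. ∎

## 3. The polynomial bounds

Let $V$ have dimension $n$ and height $\le a$. Put $S=k[V]$, $R=S^G$ and $\delta=(2ma)^m$. We use three facts about varieties over an algebraically closed field.

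**(D1)** If $\deg f_i\le d$ for all $i$, where $d\geq1$, then the closure of the image of $(f_1/f_0,\dots,f_n/f_0):\mathbb A^r\dashrightarrow\mathbb A^n$ has degree $\le d^r$. This follows from Bézout's theorem.

**(D2)** Let $Z\subset\mathbb A^n$ be an irreducible variety of degree $\le d$. The polynomials of degree $\le d$ vanishing on $Z$ have zero set $Z$, and they generate its ideal at each smooth point [Mu, proof of Theorem 1].

**(D3)** Let $Z$ be as in (D2), of dimension $\le m$. Suppose that polynomials $f_i$ of degree $\le d$ have no common zero on $Z$. Then some combination $\sum f_ig_i$ of degree $\le2d^{m+1}$ equals $1$ on $Z$ [Je, Theorem 1.1].

As in [De], we begin with the degrees of orbits.

**Lemma 3.1.** Every orbit closure in $V$ has degree $\le\delta$. The same holds over every algebraically closed extension of $k$.

*Proof.* Choose linearly independent $\gamma_1,\dots,\gamma_\ell\in\Gamma$. Let $x_\alpha$ parametrize the root subgroup of $\alpha$. The elements
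$$\prod_{\alpha<0}x_\alpha(s_\alpha)\ \prod_i\gamma_i(t_i)\ \prod_{\alpha>0}x_\alpha(s_\alpha)$$
are dense in $G$.

The coefficient of $s^j$ in the matrix of $x_\alpha(s)$ raises $\langle\,\cdot\,,\alpha^\vee\rangle$ by $2j$. So this matrix has degree $\le a$ in $s$. The exponents of $t_i$ in the matrix of $\gamma_i(t_i)$ lie in $[-a,a]$. The orbit map therefore has denominator $(t_1\cdots t_\ell)^a$ and numerators of degree $\le2ma$. Apply (D1). ∎

**Proof of Theorem B.** Let $Z$ and $Z'$ be disjoint orbit closures. Suppose some polynomial of degree $\le d$ is $0$ on $Z$ and $1$ on $Z'$. Apply Lemma 2.2 to
$$M=\{f\in S_{\le d}:\ f|_Z=0,\ f|_{Z'}\text{ is constant}\},\qquad\lambda(f)=f|_{Z'}.$$
The image of $F$ in $S$ is an invariant that is $0$ on $Z$ and $1$ on $Z'$. Since $2N\le m-1$, its degree is at most
$$d(ad+m)^{2N}\le d\,(2mad)^{m-1}.\tag{2}$$

If $v$ is outside the null cone, take $Z=\overline{Gv}$ and $Z'=\{0\}$. By Lemma 3.1 and (D2), we can take $d=\delta$. Then (2) is at most $(2ma)^{m^2+m-1}\le\Delta$. Some homogeneous component of positive degree of our invariant is nonzero at $v$. This bounds $\sigma(G,V)$.

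If two points are separated by some invariant, their orbit closures are disjoint. By (D2) and (D3), we can take $d=2\delta^{m+1}$. Then (2) is at most $(2ma)^{m(m^2+m+2)}\le(2ma)^{4m^3}$. ∎

Since $V\to\operatorname{Spec}R$ is surjective, Theorem B gives:
$$R_1,\dots,R_\Delta\ \text{ generate an $R_+$-primary ideal of }R.\tag{3}$$

**Proposition 3.2.** If $S$ is good, then $\beta(G,V)\le n\Delta$.

*Proof.* We may assume $s=\dim R\ge1$. As in [DM1], we use Hashimoto's theorem [Has] that $R$ is strongly $F$-regular when $S$ is good. Hence $R$ is Cohen–Macaulay, and $H^s_{R_+}(R)$ is concentrated in negative degrees [HH].

Let $K_\bullet$ be the Koszul complex over $R$ on a homogeneous basis $\mathbf f$ of $R_1\oplus\dots\oplus R_\Delta$. By (3), its homology has finite length. Tensor $K_\bullet$ with the Čech complex of $R_+$. The two spectral sequences give a graded isomorphism
$$R/(\mathbf f)\cong H_s\big(K_\bullet\otimes_RH^s_{R_+}(R)\big).$$
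The free module $K_s$ is generated in degrees $\le s\Delta$, so the right side vanishes in degrees $\ge s\Delta$. Thus $R$ is generated as a $k[\mathbf f]$-module in degrees $<s\Delta\le n\Delta$. ∎

**Proof of Theorem A(2).** By Weyl's dimension formula, each composition factor $L_j$ of $V^*$ has dimension $\le(a+1)^N$. So $\operatorname{Sym}L_j$ is good by Lemma 2.1. Each $S_d$ has a filtration with quotients $\bigotimes_j\operatorname{Sym}^{d_j}L_j$. Hence $S$ is good, and Proposition 3.2 applies. ∎

**Corollary 3.3.** Let $I\subset S$ be a nonzero $G$-stable homogeneous ideal. If $p\ge a(n+\operatorname{reg}I)+m$, then $(S/I)^G$ is generated in degrees $\le n\Delta$.

*Proof.* By Lemma 2.1, both $S$ and $I$ are good. So $R\to(S/I)^G$ is surjective, and Proposition 3.2 applies. ∎

## 4. Proof of Theorem A(1)

In Steps 1–3 we assume that $G$ is semisimple. Then $G$ has no nontrivial characters, so a rational invariant written in lowest terms has invariant numerator and denominator. Hence
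$$F:=k(V)^G=\operatorname{Frac}R\qquad\text{and}\qquad R=S\cap F.$$
We may assume $s=\dim R\ge1$. Put $e=(2\delta)^{n+1}$.

**Step 1. The field $F$ is generated by $R_{\le e}$.**

We use the coefficients of the ideal of the generic orbit, as in [MB]. Let $K=k(V)$, and let $x\in V(K)$ be the generic point. Let $Z$ be its orbit closure over $\overline K$, with coordinates $y=(y_1,\dots,y_n)$ on the ambient space.

Let $P\subset K[y]_{\le\delta}$ be the kernel of the substitution $y\mapsto g\cdot x$, which takes values in $K\otimes k[G]$. Then $\overline K\otimes_KP=I(Z)_{\le\delta}$. The space $P$ is the kernel of a matrix with at most $(\delta+1)^n$ columns, whose entries lie in $S_{\le\delta}$.

Order the monomials in $y$. Row reduction gives a canonical basis of $P$. Its coefficients are quotients of minors of degree $\le\delta(\delta+1)^n\le e$. The action of $G(k)$ on coefficients preserves $P$, so it fixes this basis. The coefficients therefore lie in the field $F_0$ generated by $R_{\le e}$.

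Let $\mathfrak q=I(Z)\cap F_0[y]$. By Lemma 3.1 and (D2), the ideal $\mathfrak q\overline K[y]$ has zero set $Z$ and agrees with $I(Z)$ at the generic point of $Z$. It has no embedded primes, since it comes from a prime ideal by extension of the ground field [ZS, VII §11]. Hence $I(Z)=\overline K\otimes_{F_0}\mathfrak q$.

Now let $c=f(x)/g(x)$, with $f,g\in R$ and $g\ne0$. Then $f(y)-c\,g(y)\in I(Z)$. If $c\notin F_0$, the linear independence of $1$ and $c$ over $F_0$ gives $g(y)\in\mathfrak q$. This is impossible, because $x\in Z$ and $g(x)\ne0$. So $F_0=F$.

**Step 2. A separable Noether normalization.**

Put $D=\Delta!\,e$. By (3), $R_D$ generates an $R_+$-primary ideal. So $s$ general elements $f_1,\dots,f_s\in R_D$ form a system of parameters.

By Step 1, there are $g_1,\dots,g_s\in R_{\le e}$ whose differentials form a basis of $\Omega_{F/k}$. Put $u_i=f_i+cg_i$ with $c\in k$. The form $du_1\wedge\dots\wedge du_s$ is a polynomial in $c$ with nonzero leading coefficient. Choose $c$ so that it is nonzero.

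Since $e<D$, the leading form of $u_i$ is $f_i$. By induction on degree, homogeneous module generators of $R$ over $k[f_1,\dots,f_s]$ also generate it over $A=k[u_1,\dots,u_s]$. So $R$ is finite over $A$, the ring $A$ is a polynomial ring, and $F/\operatorname{Frac}A$ is finite and separable.

A general $\theta\in R_{\le e}$ is a primitive element of this extension. Its minimal polynomial $\Pi$ lies in $k[U_1,\dots,U_s,Y]$. It is the equation of the closure of the image of $(u,\theta):V\to\mathbb A^{s+1}$, so $\deg\Pi\le D^n$ by (D1).

Put $h=(\partial\Pi/\partial Y)(u,\theta)$. This is a nonzero element of $R$ of degree at most $d:=D^{n+1}$. Euler's formula for the trace-dual basis of $1,\theta,\theta^2,\dots$ gives
$$hR\subset A[\theta].\tag{4}$$

**Step 3. One elimination.**

Consider the ideal
$$J=\{Q\in k[U,Y]:\ Q(u,\theta)\in hS\}.$$
By (4) and the equality $R=S\cap F$, the map $Q\mapsto Q(u,\theta)/h$ sends $J$ onto $R$. Moreover,
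$$J=k[U,Y]\cap(h,\ U_1-u_1,\dots,U_s-u_s,\ Y-\theta),$$
where the ideal on the right lies in $S[U,Y]$, a polynomial ring in at most $2n+1$ variables.

Dubé [Du] proved that an ideal in $\nu$ variables generated in degrees $\le d$ has, for any monomial order, a Gröbner basis in degrees $\le2(d^2/2+d)^{2^{\nu-1}}$. Using an elimination order, we see that $J$ is generated in degrees $\le2d^{2^{2n+1}}$.

The images of these generators, together with the $u_i$ and $\theta$, generate the algebra $R$. So do their homogeneous components. Hence
$$\beta(G,V)\le2Dd^{2^{2n+1}}\le d^{2^{2n+2}}.$$
Since $2\delta\le\Delta$, we have $D\le\Delta^{\Delta+n+1}$, and so $\log_2D\le(n+1)\Delta^2$. Therefore
$$\log_2\beta(G,V)\le2^{2n+2}(n+1)^2\Delta^2\le4\Delta^216^n.$$

**Step 4. Reductive groups.**

Now let $G$ be connected reductive, with derived group $G'$. Put $b=2^{4\Delta^216^n}$. By the semisimple case, $S^{G'}$ is generated by homogeneous $T$-eigenvectors of degree $\le b$. Their weights have norm $\le ab$.

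The ring $R=(S^{G'})^T$ is generated by those products of these eigenvectors that have weight zero and have no nonempty proper subproduct of weight zero.

The Steinitz lemma [GS] says that vectors of norm $\le1$ with sum zero, in an $\ell$-dimensional normed space, can be ordered so that all partial sums have norm $\le\ell$. So the factors of such a product can be ordered so that all partial sums of their weights have norm $\le\ell ab$. By minimality, the nonempty partial sums are distinct. There are at most $(2\ell ab+1)^\ell$ characters of norm $\le\ell ab$. Thus
$$\beta(G,V)\le b(2\ell ab+1)^\ell\le b^{2\ell+1}\le b^\Delta=2^{4\Delta^316^n}.\qquad∎$$

## 5. Syzygies as covariants

In this section $G$ is any linear algebraic group with a closed embedding of groups $u:\mathbb G_a\to G$. The local notation of Sections 2–4 is no longer in force. On each $G$-module, define operators $\partial_j$ by
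$$u(t)=\sum_{j\ge0}t^j\partial_j.$$

A *seed* is a finite-dimensional $G$-module $E$ with vectors $0\ne e\in E^G$ and $\eta\in E$ such that $\partial_1\eta=e$. We show in Section 6 that seeds exist. Fix one. Choose a power $q$ of $p$ such that $\partial_j=0$ on $E$ for all $j\ge q$. Put
$$Q=q^6,\qquad H_0=u(\alpha_{pQ}).$$

Let $A$ and $B$ be finite-dimensional vector spaces, and let $X=k^{\nu+1}$. Consider a matrix of linear forms
$$\Phi(x)=\sum_{j=0}^\nu x_j\Phi_j:\ A\to B.$$
We assume $\bigcap_j\ker\Phi_j=0$, which means that the columns are linearly independent over $k$. Put
$$\operatorname{Ker}\Phi=\{z\in k[X]\otimes A:\ \Phi(x)z(x)=0\},$$
$$|\Phi|=\dim X+\dim B+\sum_j\operatorname{rank}\Phi_j.$$

**Theorem 5.1.** There are $G$-modules $V_0$ and $W$, with
$$\dim V_0+\dim W\le18(\dim E)^2|\Phi|,$$
and a linear embedding $X\hookrightarrow V_0$, with the following property. For each closed subgroup scheme $H$ with $H_0\subset H\subset G$, there is a surjective linear map
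$$\Theta:(k[V_0]\otimes W)^H\to\operatorname{Ker}\Phi.$$
It is homogeneous of degree $-1$, and $\Theta(f\varphi)=f|_X\cdot\Theta(\varphi)$ for all $f\in k[V_0]^H$. Moreover, $V_0$ and $W$ embed in direct sums of copies of a single module that does not depend on $\Phi$.

We first encode $\Phi$ by six subspaces, and then encode the subspaces by six Frobenius twists of $E$. A seventh twist makes equivariance impose the equation $\Phi(x)z(x)=0$.

### 5.1. From matrices to subspaces

A *system* is a finite-dimensional vector space $Y$ with six subspaces $Y_0,\dots,Y_5$. A morphism $Y\to Z$ of systems is a linear map that sends each $Y_i$ into $Z_i$. Encoding linear maps by their graphs in this way is classical; see [Br].

**Lemma 5.2.** There are systems $Y$ and $Z$ with $\dim Y+\dim Z\le3|\Phi|$, an injective linear map $\iota:X\to Y$, and a linear isomorphism $z\mapsto F_z$ from $A$ onto the space of morphisms $Y\to Z$, such that:

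1. $F_z(\iota x)=0$ if and only if $\Phi(x)z=0$;
2. $\operatorname{rank}F_z\ge2$ whenever $z\ne0$.

*Proof.* Suppose we are given spaces $P'\subset P$ and $L$, and linear maps $\theta:P\to P$ and $\pi:P\to L$. Make $P\oplus P\oplus L$ into a system, using its three summands and the subspaces
$$\{(y,y,0)\},\qquad\{(y,\theta y,\pi y)\},\qquad P'\oplus0\oplus0.$$
A morphism between two such systems is exactly a map $f\oplus f\oplus g$ with
$$f\theta=\theta f,\qquad f(P')\subset P',\qquad g\pi=\pi f.\tag{5}$$

Choose distinct scalars $\theta_0,\dots,\theta_\nu\in k$.

- For $Y$, take $P=L=X$, $\pi=\mathrm{id}$, $\theta=\operatorname{diag}(\theta_j)$ and $P'=k\cdot(1,\dots,1)$. Put $\iota x=(0,0,x)$.
- For $Z$, take $P=\bigoplus_j\operatorname{im}\Phi_j$ and $L=B$. Let $\pi$ be the sum map, let $\theta$ act by $\theta_j$ on the $j$th summand, and put $P'=\{(\Phi_jz)_j:z\in A\}$.

The first condition in (5) says that $f(x)=(x_jb_j)_j$ for some $b_j\in\operatorname{im}\Phi_j$. The second says that $b_j=\Phi_jz$ for all $j$ and some $z\in A$. This $z$ is unique by our assumption on $\Phi$. The third says that $g(x)=\Phi(x)z$, which gives (1). If $z\ne0$, then $f\ne0$, which gives (2). ∎

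### 5.2. From subspaces to modules

Choose a basis of $E$ containing $e$ and $\eta$. For $0\le i\le6$, let $E_i$ be the $G$-module obtained by raising all matrix coefficients of $E$ to the power $q^i$. Let $e_i,\eta_i\in E_i$ be the corresponding basis vectors.

On $E_i$, the operator $\partial_j$ vanishes unless $j=q^ij'$ with $0\le j'<q$. We have
$$\partial_{q^i}\eta_i=e_i,\qquad\partial_{q^i}E_j=0\quad(j\ne i).\tag{6}$$

Let $\overline E$ be the quotient of $E_0\oplus\dots\oplus E_5$ in which $e_0,\dots,e_5$ are identified with a single vector $\bar e$. It contains $E_0,\dots,E_5$ as submodules. Fix a linear form $\varepsilon$ on $\overline E$ with $\varepsilon(\bar e)=1$.

For a system $Y$, with trivial $G$-action, define the $G$-module
$$M(Y)=Y\otimes\bar e+\sum_{i=0}^5Y_i\otimes E_i\ \subset\ Y\otimes\overline E.$$
A morphism $F:Y\to Z$ induces a $G$-map $M(F)=F\otimes1:M(Y)\to M(Z)$. The next lemma is a partial converse.

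**Lemma 5.3.** Let $\psi:M(Y)\to M(Z)$ be a linear map that commutes with $\partial_{q^i}$ for $0\le i\le5$. Then
$$\psi^\flat(y)=(1\otimes\varepsilon)\,\psi(y\otimes\bar e)$$
defines a morphism of systems $\psi^\flat:Y\to Z$. Also, $M(F)^\flat=F$.

*Proof.* Let $y\in Y_i$. By (6),
$$\psi(y\otimes\bar e)=\psi\big(\partial_{q^i}(y\otimes\eta_i)\big)\in\partial_{q^i}M(Z)\subset Z_i\otimes\overline E.$$
So $\psi^\flat(y)\in Z_i$. The last assertion holds because $\varepsilon(\bar e)=1$. ∎

### 5.3. Proof of Theorem 5.1

**The modules.** Let $\Lambda\subset E_6^*$ be the submodule of forms vanishing on $e_6$. Choose $w\in E_6^*$ with $w(e_6)=1$. Then $gw-w\in\Lambda$ for all $g\in G$. On $E_6^*$ we have
$$u(t)\equiv1+t^Q\partial_Q\pmod{t^{Q+1}},\qquad\partial_Q\lambda=-\lambda\circ\partial_Q.$$

Put $w'=\partial_Qw\in\Lambda$, and define $\tau:E_6^*\to k$ by $\tau(\lambda)=-\lambda(\eta_6)$. By (6), $\tau(\partial_Q\lambda)=\lambda(e_6)$. Hence
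$$\tau(w')=1,\qquad\tau(\partial_Q\Lambda)=0.\tag{7}$$

Take $Y$, $Z$ and $\iota$ from Lemma 5.2. For $x\in X$, put $v_x=w\otimes\iota x\otimes\bar e$. Define
$$V_0=\{v_x:x\in X\}\oplus\big(\Lambda\otimes M(Y)\big)\ \subset\ E_6^*\otimes M(Y),$$
$$W=\Lambda\otimes M(Z).$$
Since $gw-w\in\Lambda$, the space $V_0$ is a $G$-submodule, and the projection $\xi:V_0\to X$ with kernel $\Lambda\otimes M(Y)$ is $G$-invariant. We embed $X$ in $V_0$ by $x\mapsto v_x$.

Both $V_0$ and $W$ embed in sums of copies of $E_6^*\otimes\overline E$. In total, $\dim Y+\dim Z\le3|\Phi|$ copies suffice. Since $\dim\overline E\le6\dim E$, the dimension bound follows.

**Definition of $\Theta$.** Let $\varphi:V_0\to W$ be an $H$-equivariant polynomial map. Since $H\supset H_0$,
$$\varphi(u(t)v)\equiv u(t)\varphi(v)\pmod{t^{Q+1}},\tag{8}$$
identically in $v$. We also have
$$u(t)v_x\equiv v_x+t^Q\,w'\otimes\iota x\otimes\bar e\pmod{t^{Q+1}}.\tag{9}$$
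Let $d\varphi_x:V_0\to W$ be the differential of $\varphi$ at $v_x$. Define
$$\psi_x:M(Y)\to M(Z),\qquad\psi_x(y)=(\tau\otimes1)\,d\varphi_x(w'\otimes y).$$

Differentiate (8) with respect to $v$ at $v_x$, and reduce modulo $t^Q$. By (9), the point $v_x$ is fixed modulo $t^Q$. So $d\varphi_x$ commutes with $\partial_j$ for all $j<Q$. On $\Lambda\otimes M(Y)$ and on $\Lambda\otimes M(Z)$, these operators act as $1\otimes\partial_j$. Hence $\psi_x$ commutes with $\partial_{q^i}$ for $0\le i\le5$.

By Lemmas 5.3 and 5.2, there is a unique $z(x)\in A$ with
$$\psi_x^\flat=F_{z(x)}.$$
Put $\Theta(\varphi)=z$. The coordinates of $z(x)$ are fixed linear combinations of the entries of $d\varphi_x$. So $z$ is a polynomial map, and $\Theta$ is linear and homogeneous of degree $-1$.

**The image of $\Theta$ lies in $\operatorname{Ker}\Phi$.** Put $v=v_x$ in (8) and compare the coefficients of $t^Q$. By (9),
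$$d\varphi_x(w'\otimes\iota x\otimes\bar e)=\partial_Q\,\varphi(v_x).$$
By (6), $\partial_Q$ kills $M(Z)$. Also, $\partial_j$ kills $\Lambda$ for $0<j<Q$. So the right side lies in $(\partial_Q\Lambda)\otimes M(Z)$, and by (7) it is killed by $\tau\otimes1$.

Thus $\psi_x(\iota x\otimes\bar e)=0$, and so $F_{z(x)}(\iota x)=0$. Lemma 5.2(1) gives $\Phi(x)z(x)=0$.

**Surjectivity.** Given $z\in\operatorname{Ker}\Phi$, define
$$\varphi_z(v)=\big(1\otimes M(F_{z(\xi(v))})\big)(v)\ \in\ E_6^*\otimes M(Z).$$
This polynomial map is $G$-equivariant, because $\xi$ is invariant and each $M(F)$ is a $G$-map.

Write $v=v_x+v'$ with $v'\in\Lambda\otimes M(Y)$. The contribution of $v_x$ to $\varphi_z(v)$ is $w\otimes F_{z(x)}(\iota x)\otimes\bar e=0$. Hence
$$\varphi_z(v_x+v')=\big(1\otimes M(F_{z(x)})\big)(v')\in W.$$
For this map, (7) gives $\psi_x=M(F_{z(x)})$. So $\Theta(\varphi_z)=z$.

**Multiplication by invariants.** Let $f\in k[V_0]^H$. By the Leibniz rule,
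$$d(f\varphi)_x-f(v_x)\,d\varphi_x=\varphi(v_x)\cdot df_{v_x},$$
and the right side has rank $\le1$. So the morphism $F_z$ attached to
$$z=\Theta(f\varphi)(x)-f(v_x)\,\Theta(\varphi)(x)$$
has rank $\le1$. By Lemma 5.2(2), $z=0$. ∎

**Corollary 5.4.** Put $V=V_0\oplus W^*$. For every $H$ as in Theorem 5.1, the $k[X]$-module $\operatorname{Ker}\Phi$ is generated in degrees $\le\beta(H,V)-2$.

*Proof.* We may assume that $\beta(H,V)$ is finite. The ring $k[V]^H$ is bigraded. Its parts of degree $0$ and $1$ in the second summand are $k[V_0]^H$ and $(k[V_0]\otimes W)^H$. Choose bihomogeneous algebra generators of total degree $\le\beta(H,V)$. Those of degree $1$ in the second summand generate $(k[V_0]\otimes W)^H$ over $k[V_0]^H$. As polynomial maps on $V_0$, they have degree $\le\beta(H,V)-1$. Apply $\Theta$. ∎

## 6. Proofs of the lower bounds

### 6.1. Seeds exist

First let $G$ be connected reductive, with any closed embedding of groups $u:\mathbb G_a\to G$. Let $\mathrm{St}=\nabla((p-1)\rho)$ be the first Steinberg module of a finite central cover of $G$. Then $E=\operatorname{End}\mathrm{St}$ is a $G$-module of dimension $p^{2N}$. We use this in two cases: $u$ is a root subgroup, which lifts to the cover; or $G=SL_d$, where no cover is needed.

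The module $\mathrm{St}$ is projective over the first Frobenius kernel [Ja, II.10.2], and hence over its subgroup scheme $u(\alpha_p)$. So $\mathrm{St}$ is a sum of copies of $k[y]/(y^p)$, with $\partial_1$ acting as multiplication by $y$. On $E$, the operator $\partial_1$ is the commutator with $y$. Since $[y,-d/dy]=\mathrm{id}$, the vectors $e=\mathrm{id}$ and $\eta=-d/dy$ make $E$ a seed.

Now let $G$ be any linear algebraic group whose identity component is not a torus. Then $G$ has a closed subgroup isomorphic to $\mathbb G_a$. Embed $G$ in some $SL_d$ and restrict the seed just constructed.

For $G=\mathbb G_a$, the two-dimensional module with $u(t)\eta=\eta+te$ is a seed with $q=p$. It gives $H_0=\alpha_{p^7}$.

### 6.2. A small matrix with large syzygies

We use the following theorem of Bayer and Stillman [BS], which is based on the construction of Mayr and Meyer [MM]. See also [BM, Example 3.9].

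> There is an absolute constant $C_0$ with the following property. For every field $k$ and every $r\ge1$, there are $\nu,t\le C_0r$ and nonconstant polynomials $f_1,\dots,f_t\in k[x_1,\dots,x_\nu]$, each of degree $\le C_0$ and with at most two terms, whose syzygy module is not generated by vectors with entries of degree $\le2^{2^r}$.

Write $f_j=\sum_\mu c_{j\mu}\mu$, where $\mu$ runs over monomials. Introduce an unknown $z_{j,\mu}$ for each $j$ and each monomial $\mu$ dividing a term of $f_j$. For each $\mu\ne1$, choose a variable $x_{i(\mu)}$ dividing $\mu$. Let $x_0$ be a new variable, and let $\Phi$ be the matrix of the equations
$$x_0z_{j,\mu}-x_{i(\mu)}z_{j,\,\mu/x_{i(\mu)}}=0\quad(\mu\ne1),\qquad x_0\sum_{j,\mu}c_{j\mu}z_{j,\mu}=0.$$
The first set of equations has no nonzero constant solution, so $\bigcap_i\ker\Phi_i=0$. There are $O(r)$ variables and equations, with $O(r)$ terms in total. Hence $|\Phi|\le C_1r$ for an absolute constant $C_1$.

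When $x_0=1$, the equations say that $z_{j,\mu}=\mu z_{j,1}$ and $\sum_jf_jz_{j,1}=0$. Every polynomial solution with $x_0=1$ can be homogenized. So the map
$$z\mapsto(z_{j,1}|_{x_0=1})_j$$
sends $\operatorname{Ker}\Phi$ onto the syzygy module of $f_1,\dots,f_t$. It takes generating sets to generating sets and does not increase degrees. Therefore $\operatorname{Ker}\Phi$ is not generated in degrees $\le2^{2^r}$.

Put $C=18C_1$. Corollary 5.4 now gives a $G$-module $V$ with
$$\dim V\le C(\dim E)^2r,\qquad\beta(H,V)>2^{2^r}\quad\text{for all }H_0\subset H\subset G.\tag{10}$$

### 6.3. Conclusion

**Proof of Theorem C.** Fix a seed $E$. For large $n$, apply (10) with $r=\lfloor n/(C(\dim E)^2)\rfloor$. Add trivial summands to reach dimension $n$; this does not decrease $\beta$. All matrix coefficients of the resulting module lie in the span of $1$ and the matrix coefficients of $E_6^*\otimes\overline E$ and its dual. Take this span as $\mathcal C$. ∎

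**Proof of Theorem A(3).** Let $u$ be a root subgroup, and take $E=\operatorname{End}\mathrm{St}$. Then $(\dim E)^2=p^{4N}$.

The weights of $\mathrm{St}$ lie in the convex hull of the Weyl orbit of $(p-1)\rho$. So $E$ has height $\le\kappa(p-1)$, and $\partial_j=0$ on $E$ for $j>\kappa(p-1)$. We may therefore choose $q$ with $p\le q\le\kappa p^2$. The module $V$ in (10) then has height at most
$$\kappa(p-1)(q^6+q^5)\le\kappa pq^6\le\kappa^7p^{13}.$$
Its dimension is at most $Cp^{4N}r$, and $\beta(G,V)>2^{2^r}$. ∎

**Remark.** We have not optimized the constants, and we do not locate the exact transition between parts 2 and 3 of Theorem A. The modules in (10) are not semisimple. Our results do not decide whether a polynomial bound holds for semisimple modules in small characteristic.
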